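# Near-Optimal Dynamic Maintenance of the Planar Graph Metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dynamic Planar Distance Problem is to answer exact distance queries in an $n$-vertex planar graph whose edge weights change online. The best known bound, $\tilde O(n^{2/3})$ time per operation, goes back to Fakcharoenphol and Rao [FOCS'01]. Abboud and Dahlgaard [FOCS'16] proved a conditional lower bound of $n^{1/2-o(1)}$.

We close this gap for undirected graphs. For every $\varepsilon>0$ we give a randomized data structure with $O(n^{1/2+\varepsilon})$ amortized update time and $O(n^{1/2+\varepsilon})$ query time, for arbitrary nonnegative integer weights. The exponent is optimal under the Online Matrix-Vector conjecture. The main step is to maintain the distances among the $k$ boundary vertices of a piece of the graph in amortized time almost linear in $k$, although one update can change all $k^2$ of them.

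## 1 Introduction

Abboud, Gawrychowski, Mozes and Weimann [AGMW18] determined, up to logarithmic factors, how many bits describe the distances among $k$ vertices of an unweighted planar graph. They related this question to several polynomial gaps in our understanding of the planar metric. The gap for distance labels has recently been closed [Lab26a, Lab26b]. This paper is about the gap for dynamic algorithms.

**Definition 1.1 (The Dynamic Planar Distance Problem).** We are given an undirected planar graph on $n$ vertices. Each edge weight is $\infty$ or a nonnegative integer that fits in a machine word. An *update* changes the weight of one edge. A *query* asks for the current distance between two vertices. Operations arrive online.

Fakcharoenphol and Rao [FR06] cut the graph into pieces of size $r$ and store the distances among the boundary vertices of each piece. An update recomputes one such matrix in $\tilde O(r)$ time, and a query takes $\tilde O(n/\sqrt r)$ time. This gives $\tilde O(n^{2/3})$ per operation. Later work improved the logarithmic factors [Kle05, INSW11, KMNS12, GK18], but not the exponent; see [KW26] for a recent account.

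**Open Question 1.** Can updates and queries both be supported online in roughly $\sqrt n$ time?

**Lower bounds.** Abboud and Dahlgaard [AD16] rule out amortized time $O(n^{1/2-\varepsilon})$ per operation, already for weight updates in undirected grids. They state this under the APSP conjecture, which has since been refuted [AV26]. As they point out, it also holds under the Online Matrix-Vector (OMv) conjecture, which permits arbitrary polynomial preprocessing [HKNS15].

**Relaxations.** Time $\tilde O(\sqrt n)$ is known for $(1+\varepsilon)$-approximate distances [ACG12]. Das, Probst Gutenberg and Wulff-Nilsen [DPW22] achieve it for exact distances, even in digraphs, if the updates are known in advance or only decrease weights. They pose Open Question 1 and identify weight increases as the obstacle.

**Compressed matrices.** The unit-Monge property compresses boundary matrices of unweighted graphs [AGMW18], and Monge matrices with small cores can be multiplied quickly [Tis15, GGK25]. With general weights, a boundary matrix needs $\Omega(k^2)$ bits [GPPR04]. So we cannot afford to rewrite it after an update.

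### 1.1 Our Results

**Theorem 1.2.** For every fixed $\varepsilon>0$, there is a data structure for the Dynamic Planar Distance Problem that answers each query in $O(n^{1/2+\varepsilon})$ time. Initialization and any $N$ updates take $O((n+N)\,n^{1/2+\varepsilon})$ time in total. The answers and the time bounds hold with high probability over any polynomially long sequence of operations, even if it is chosen adaptively.

Under the OMv conjecture, the exponent of the problem is therefore exactly $1/2$. Weight updates include deleting and restoring edges. We leave open directed graphs, worst-case updates, insertions outside the underlying planar graph, and whether unweighted graphs allow an exponent below $1/2$.

### 1.2 Technical Overview

We assemble the graph from discs and annuli, using Baker-style slices as in [AGMW18]. Every assembly step reduces to products of the form $\min_u(A[s,u]+F[u,v])$, where $u$ is the first separator vertex on the path from $s$ to $v$.

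The matrix $A$ is Monge. The matrix $F$ is not, because a path may cross the separator many times. Our first observation is that $F$ violates the Monge property only at entries that are dominated for every source. Lowering these entries makes it Monge without creating any path that is too short.

We then find the minimum by branch and bound over intervals of separator vertices. A lower bound for an interval at one pair $(s,v)$ transfers to other pairs, as in Lipschitz optimization [Shu72]. The search is a lazy relative of the tournament trees used for envelopes and Monge products [OvL81, GGK25]. We remember every bound and reuse it whenever the region of the plane that it describes contains no recent update.

Almost all of the work can be charged to bounds that are needed again and again. The key lemma says that any one edge lies in the regions of only about $k$ of them. Applying it at several time scales gives the amortization. Keeping information that is temporarily hidden by newer edges is an idea from dynamic shortest paths in general graphs [DI04, Tho04].

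## 2 Preliminaries

Fix a large constant $h$ and let $t=\lceil n^{1/h}\rceil$. The notation $\hat O(\cdot)$ hides a factor $t^{O(1)}$, whose exponent does not depend on $h$, and polylogarithmic factors, whose exponents may. We restart after every *phase* of $t^h$ updates.

Replace $\infty$ by a sufficiently large number. Scale the weights up and add independent random positive integers of polynomial size. By the isolation lemma [MVV87], shortest paths are then unique in each of the polynomially many graphs considered in a phase. Two shortest paths of the same graph therefore meet in at most one subpath. Correct answers reveal nothing about the random bits, so adaptivity does not help the adversary.

Given two faces of a plane graph, we can *unroll* the annulus between them into an infinite periodic strip, its universal cover (cf. [Eri10]). Two shortest paths that join the two faces have winding numbers within $O(1)$ of each other.

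### 2.1 The Monge property

A matrix $M$ is *Monge* if $M[x,y]+M[x',y']\le M[x,y']+M[x',y]$ for $x<x'$ and $y<y'$. Two paths whose ends alternate around a face must meet, so their ends can be exchanged. We call this *uncrossing*.

**Lemma 2.1.** Let $M$ be Monge on $\mathbb Z^2$, with $M[x+k,y+K]=M[x,y]$. Then $M[x,y+jK]$ is convex in $j$. The entries that minimize it form the region between two increasing staircases.

*Proof.* The quantity $\delta(x,y)=M[x,y+K]-M[x,y]=M[x-k,y]-M[x,y]$ is nonincreasing in $x$ and nondecreasing in $y$. An entry is a minimizer exactly when $\delta(x,y)\ge0\ge\delta(x,y-K)$. ∎

The structural part of the next lemma is well known; see [LP19, ZP26].

**Lemma 2.2.** Let $x,y$ be any vertices, and let $s$ range over a set of vertices on one face. Then $g(s)=d(x,s)-d(y,s)$ is cyclically unimodal. Given interval sums of $s^ig(s)$ for $i=0,1,2$, its extrema and any sublevel set can be found with $\tilde O(1)$ accesses.

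*Proof.* Suppose $g(s_1),g(s_3)<\lambda\le g(s_2),g(s_4)$ for four vertices in cyclic order. The shortest paths from $x$ to $s_1,s_3$ meet those from $y$ to $s_2,s_4$. A common vertex has both $g<\lambda$ and $g\ge\lambda$, a contradiction.

Hence $g-\lambda$ changes sign at most twice on an interval, and it vanishes there exactly when its three moments do. This lets binary search skip constant stretches. ∎

**Lemma 2.3 ([FR06]).** Suppose a graph with nonnegative weights is a union of complete bipartite blocks with Monge weight matrices, and the side lengths of the blocks sum to $k$. Single-source distances can be computed with $\tilde O(k)$ time and matrix accesses.

The distances among $k$ vertices on one or two faces split into such blocks of total side length $O(k\log k)$. For two faces, first split by winding number and use Lemma 2.1.

**Lemma 2.4.** Suppose we have access to the distances among $k$ terminals on one face. Add nested chords between terminals, and let $\sigma,\phi$ be the faces at the two ends. Unroll between them. From a terminal $a$ on $\sigma$, we can find in $\tilde O(k)$ accesses the distance to every lift of a terminal of $\sigma$ or $\phi$ within $O(1)$ periods of its nearest lift.

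*Proof.* Lemma 2.3 finds the nearest lifts. The translates of a shortest path from $a$ to $\phi$ cut the strip into slabs, and all nearest lifts lie in the two slabs at $a$. A shortest path need not leave the slabs between its ends. So we keep $O(1)$ lifts of each terminal and apply Lemma 2.3 again. ∎

## 3 The Data Structure

### 3.1 Discs and annuli

After a preparation described below, we subdivide every edge into three. The middle edge is a *link*, and one of the outer edges carries the weight. Deleting all links leaves disjoint stars. A *piece* is a connected union of stars and links. Its *ports* are the ends of its missing links, so they have degree one.

A *disc* is a piece with all ports on one face, and an *annulus* has them on two. A *ladder* is a sequence of missing links that are nested chords of one face. We use four operations:

1. Join two discs by one link.
2. Add a ladder to a disc, obtaining a disc.
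3. Add a ladder, the *seam*, to a disc, obtaining an annulus.
4. Fill the inner face of an annulus with a disc, adding all links between them.

Let $k_P$ be the number of ports of the operands from which a piece $P$ is made.

**Lemma 3.1.** The graph can be assembled from $O(n)$ stars so that, for every star, $\sum k_P=\tilde O(\sqrt n)$ over the pieces $P$ containing it.

*Proof.* Triangulate with infinite edges and expand each vertex into a cycle of weight zero. The graph is now cubic, so its dual is a triangulation.

Run a breadth-first search in the dual. For each $i$, consider the components of the triangles whose vertices all have depth at least $i$. These components are nested, and their boundaries are edge-disjoint simple cycles [KMS13]. By averaging, for some residue of $i$ modulo $\lceil\sqrt n\rceil$ the cycles have total length $O(\sqrt n)$. They cut the graph into a tree of slices.

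Subdivide the primal edges crossing each chosen cycle, and join the new vertices by a cycle of infinite edges that belongs to the outer slice. The holes of a slice now have disjoint boundaries in the dual.

In each slice take the following dual forest, rooted at the outer cycle. It has all search-tree edges, each hole boundary except one edge, and one edge attaching each hole. Its depth is $O(\sqrt n)$. The remaining edges form a primal tree of degree at most four, in which holes are leaves.

Call the hole that encloses the most vertices *heavy*. Treat the contents of every other hole as a single disc. Cut along the outer cycle, the heavy hole, and the forest path between them, which will be the seam. Then repeatedly choose a balanced edge of the primal tree, and cut it together with the forest paths from its two dual ends. The cut stays connected, so all parts are discs. Each step is undone by operation 1 and at most two operations 2. The recursion has depth $O(\log n)$, and each disc has $O(\sqrt n\log n)$ ports. Finally, operations 3 and 4 close the seam and fill the heavy hole.

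A star lies inside $O(\log n)$ holes that are not heavy, so it takes part in the recursions of $O(\log n)$ slices. All operations 4 together have size $O(\sqrt n)$. ∎

### 3.2 Versions and tables

An *epoch* of level $i$, for $0\le i\le h$, is an aligned block of $t^{h-i}$ time steps. Let $T_i$ be the current epoch of level $i$ and $\tau_i$ its first step. An edge is *marked* in an epoch if it is updated during the epoch, after the first step. By convention all edges are marked in $T_{-1}$.

For $0\le j\le l\le h$, *version* $(j,l)$ gives each edge its maximum weight over the time interval $[\tau_j,\tau_l]$. It is renewed at the start of each epoch of level $l$. Version $(h,h)$ is the current graph.

If a piece has no update in $(\tau_{l-1},\tau_l]$ and $j<l$, its version $(j,l)$ is its version $(j,l-1)$. If it has no update in $(\tau_{j-1},\tau_j]$, its version $(j,j)$ is its version $(j-1,j)$. We build a version only in the other cases. Thus a piece with $N_P$ updates in a phase builds $\hat O(1+N_P)$ versions.

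A *table* holds the distances from a set $S$ of ports on one face to a set of targets. For each target, it partitions $S$ into intervals. On each interval the distance is a constant plus a function stored earlier. Chains of such references will have length $\hat O(1)$. With prefix sums, a table supports the accesses of Lemma 2.2 in $\hat O(1)$ time.

**Counters.** We will need to test whether a closed curve touches or encloses a recently updated edge. Place two *side points* next to each edge, one on each side. Draw the boundary of a piece through its ports, keeping its side points inside.

From each side point draw a curve that leaves the pieces containing it one after another and crosses only links. It can avoid all other pieces except the annuli around it, which it crosses along their seams. Along with the length of a path, a table reports:

- for each $i$, the number of updates since $\tau_i$ on the edges of the path;
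- for each $i$, its signed crossings with the curves of the updates to the piece since $\tau_i$;
- its signed crossings with the seam and with the chunks of the enclosing calls in Lemma 3.3.

These are $\hat O(1)$ additive counters. We also tabulate the crossings along the boundary, in $\hat O(k_P)$ time per version. Curves that pass through an annulus are accounted for by its seam counter.

The counters determine how each path lifts to each strip that we use. For a closed curve made of $O(1)$ paths and boundary arcs, they also give its total winding number around the side points of the updates since $\tau_i$.

### 3.3 Reduction to products

A *product* consists of connected plane graphs $H\subseteq G$ and two different faces $\sigma,\phi$ of $H$. The rest of $G$ is drawn inside $\phi$ and attached at ports. The *sources* $S$ are ports on $\sigma$. There are two types.

- **Type I.** The rest of $G$ is a ladder. The *targets* $V$ are ports of $\phi$ that lie on a common face $\nu$ of $G$. The *rows* are the ends of the ladder and the targets.
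- **Type II.** The targets are the sources. The rows are the attachment ports.

The inputs are tables for $d_H$ from the sources to the rows and for $d_G$ from the targets to the rows. Type II also receives $d_H$ on $S\times S$, and the distances of Lemma 2.4 from the first and last source. The output is a table for $d_G$ from $S$ to $V$.

**Theorem 3.2.** Consider a product inside a piece $P$, with $K$ rows and $m$ targets. All versions of its output in one phase can be built in $\hat O\big((K+m)(|P|+N_P)\big)$ time. An output function reaches a table for $d_H$ after $O(\log n)$ references.

In type I this bound does not depend on the number of sources. Sections 4 to 7 prove the theorem.

If the sources occupy a stretch of the same face as the rows, we separate them by an auxiliary edge that is heavier than all others together. It joins the neighbors of the first and last source and changes no distance.

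**Lemma 3.3.** Let $J$ be a ladder of $k$ links. Let $S$ lie on another face or beyond an end of $J$. Suppose we have tables among the ports of $J$, and from $S$ to those ports. The distances from $S$ to these ports after adding $J$ can be computed by products whose values $K+m$ sum to $\hat O(k)$.

*Proof.* For one link, use Lemma 2.2. Otherwise split $J$ into at most $t$ chunks.

Suppose the links still missing are consecutive. We add an end chunk $J'$ as follows, where $U$ is the set of ports of the other missing links. A recursive call with ladder $J'$ and sources $U$ gives the new distances from $U$ to the ports of $J'$. A type II product then gives the new distances on $U\times U$, and a type I product gives those on $S\times U$.

Add one half of the chunks, one by one, and recurse on the other half. Do the same with the halves exchanged. After $O(t\log t)$ additions we have, for each chunk, the tables of the graph in which only that chunk is missing. One more recursive call per chunk, with sources $S$, finishes the computation.

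The total size satisfies $C(k)=O(t\log t)\,(C(k/t)+k)$. The depth is at most $h$, so $C(k)=\hat O(k)$. ∎

*Proof of Theorem 1.2.* For every piece we keep the distances among its ports. Operation 1 needs $O(1)$ intervals per target. Operations 2 and 3 use Lemma 3.3, one type II product for each resulting face, and one type I product between the two faces of an annulus.

For operation 4, join the disc to the annulus by an auxiliary edge, so that the missing links form a ladder. Apply Lemma 3.3, and then a type II product in which $H$ is the annulus. Here Lemma 2.4 is run once per version of the annulus and is charged to operation 3. The output refers only to the annulus, so reference chains do not grow along nested heavy holes. They pass through $\hat O(1)$ products.

By Theorem 3.2 and Lemma 3.1, a phase with $N$ updates costs $\sum_P\hat O(k_P(|P|+N_P))=\hat O((n+N)\sqrt n)$.

For a query, take the stars of the two vertices and the siblings of all their ancestors. These pieces and the links between their ports partition the graph, and they have $\tilde O(\sqrt n)$ ports. Lemma 2.3 answers the query in $\hat O(\sqrt n)$ time. Choosing $h$ large enough proves the theorem. ∎

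## 4 Making a Product Monge

Fix a product and a version. Unroll $H$ between $\sigma$ and $\phi$, with the sources on top and the rows at the bottom. Both are numbered from left to right. Write $\tilde d$ for distance in this strip. The matrix $A[s,u]=\tilde d(s,u)$ is Monge. We use one period $a,\dots,b$ of sources.

In type I, unrolling $G$ between $\sigma$ and $\nu$ gives a strip $\tilde G$ that contains the strip of $H$. The targets are now all lifts of $V$, from left to right. Put $F[x,v]=d_{\tilde G}(x,v)$.

In type II, we order the targets from right to left and put $F[x,v]=d_G(x,v)$. By symmetry we only need pairs with $s$ to the left of $v$, so we omit the target $a$. Let $v^-$ be the translate of $v$ one period to the left. We keep the rows $|x|<L=n^5$ and add two artificial ones, with
$$F[L,v]=\tilde d(a,v),\qquad F[-L,v]=\tilde d(b,v^-),\qquad A[a,L]=A[b,-L]=0.$$

A path realizing $A$ is a *ray*, and a path realizing $F$ is a *tail*. An *arc* of a tail is a maximal subpath inside $H$, viewed in the strip. In type II all its lifts count. An arc *cuts off* a row if it strictly separates that row from $a$.

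### 4.1 Smoothing the tails

We give each step between adjacent rows a cost, in one of two ways:

- *canonical:* $z(u,u+1)=A[a,u+1]-A[a,u]$ and $z(u,u-1)=A[b,u-1]-A[b,u]$;
- *periodic:* $z(u,u')=\max_{s\in S}\big(d_H(s,u')-d_H(s,u)\big)$.

The algorithm uses periodic costs in type I and canonical costs in type II. In both cases opposite steps have nonnegative sum, and $z(u,u')\le A[s,u']-A[s,u]$ for some top vertex $s$. Let $Z(u,x)$ be the total cost of stepping from $u$ to $x$.

**Lemma 4.1.** Suppose a tail of length $\lambda$ from $y$ to $v$ begins with an arc that cuts off $u$. Let $x$ be the row where the arc ends. If it ends on top, let $x=\pm L$ according to its side. Then $Z(u,x)+F[x,v]\le\lambda-\tilde d(y,u)$.

*Proof.* By symmetry assume $y<u<x$. For $w\ge y$ and any top vertex $s$, uncrossing gives $A[s,w+1]-A[s,w]\le\tilde d(y,w+1)-\tilde d(y,w)$. Summing gives $Z(u,x)\le\tilde d(y,x)-\tilde d(y,u)$, as required.

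If the arc ends on top, translate it so that it ends at $v$. It still cuts off $u$. Uncrossing gives $\tilde d(a,v)-\tilde d(a,u)\le\tilde d(y,v)-\tilde d(y,u)$. ∎

To break ties we use formal infinitesimals $0<\eta\ll\delta\ll\epsilon_v\ll\epsilon_{v'}$ for $v<v'$. Every number we compute contains $O(h)$ of them. Define
$$E[u,v]=\min_x\big(Z(u,x)+|u-x|\delta+F[x,v]-x\epsilon_v\big).$$
The unique minimizer is the *anchor* of $u$ at $v$. The row $u$ is *active* if it is its own anchor. Otherwise it *leans* left or right, toward its anchor. Anchors are active, and the rows between $u$ and its anchor share that anchor.

In type II we use $E$ only for $|u|\le n^4$. Since $F$ is periodic, Lemma 2.1 shows that an anchor other than $\pm L$ lies at most one period beyond $u$ or beyond the nearest lifts from $a$ and $b$. An arc spans at most $n$ periods, so the cutoff at $L$ never matters.

**Lemma 4.2.** The matrix $E$ is Monge.

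*Proof.* Let $u<u'$ and $v<v'$. Let $x$ be the anchor of $u$ at $v'$, and $x'$ the anchor of $u'$ at $v$. If $x\ge x'$, the two sequences of steps overlap and we exchange their anchors.

Suppose $x<x'$. By the triangle inequality for steps, it suffices to show
$$E[x,v]+E[x',v']\le E[x,v']+E[x',v].$$
The right side has $\epsilon_{v'}$-coefficient $-x$. So it suffices to find candidates for the left side with no larger integer part, in which the candidate for $v'$ is greater than $x$.

If the two tails meet, exchange their suffixes. This also covers $x'=L$: the path from $a$ to $v$ encloses $v'$, so it meets the other tail. The case $x=-L$ is symmetric.

Now suppose the tails are disjoint. If no arc of theirs cuts off $x$ or $x'$, then both tails extend to $\sigma$ by disjoint curves, in order. We get two disjoint curves with alternating ends in a disc, which is $\tilde G$ in type I and $G$ in type II. This is impossible. By Lemma 4.1, an active row is not cut off by its own tail. So one tail cuts off the other's row.

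Suppose an arc of the tail of $x$, from $y$ to $x_0$, cuts off $x'$. Then $x_0>x$. For $E[x',v']$ use the candidate $x_0$. For $E[x,v]$ use $x$ itself, walking to $y$, then to $x'$, then to $v$. By Lemma 4.1, the term $\tilde d(y,x')$ cancels.

If the tail of $x'$ cuts off $x$, argue symmetrically. The candidate for $v'$ is then $x'$. ∎

Consequently, a row leans left on a prefix of the targets and leans right on a suffix.

For a *point* $p=(s,v)$ define
$$f_u(p)=A[s,u]+E[u,v]+u\eta,\qquad g_u(p)=A[s,u]+F[u,v]-u\epsilon_v+u\eta .$$
Thus $f_u\le g_u$, with equality for active rows, and different rows never tie. We say that $u$ *beats* $w$ at $p$ if $f_u(p)<f_w(p)$. Points are ordered coordinatewise. We have proved:

$$\text{for } w<u,\text{ the difference } f_u-f_w\text{ is nonincreasing in }p. \tag{M}$$

In type II the analysis uses two more rows, called *sentinels*, at the far left and far right. For them $f$ and $g$ both equal
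$$\tilde d(s,v^-)-\tfrac12+2L\epsilon_v\qquad\text{and}\qquad \tilde d(s,v)-\tfrac12-2L\epsilon_v,$$
respectively. Where $s$ is not to the left of $v$, the right sentinel instead takes values that decrease sufficiently fast. Property (M) extends to the sentinels. For a change of source, uncross with a ray. For a change of target, argue as in the case $x'=L$ above.

### 4.2 The entries that we can evaluate

In type I we restrict the targets to $O(1)$ periods that contain the ends of all shortest paths from our sources. One brute-force evaluation locates these periods.

A row $u$ is *known* at a point $(s,v)$ in range if $A[s,u]=d_H(s,u)$ and, in type I, no translate of $v$ gives $E[u,\cdot]$ a smaller integer part. By Lemma 2.1, each row is known on a rectangle, and the rows known at a point form an interval. Only $O(K)$ rows are ever known.

By the definition of $z$:

$$\text{if a known row leans toward a known neighbor, that neighbor beats it.} \tag{L}$$

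With canonical costs, (L) holds for all rows.

**Lemma 4.3.** After $\hat O(K+m)$ preprocessing, we can find the known rows at a point, and the value and anchor of a known row, in $\hat O(1)$ time.

*Proof.* Lemma 2.2 gives the periodic costs, and Lemma 2.4 gives the canonical ones. On each side of $u$, the cost $Z(u,x)$ is a difference of prefix sums. So $E[u,v]$ is a range minimum over shifted copies of the functions $d_G(x,\cdot)$. By Lemma 2.2, any two of these cross $O(1)$ times. Hence the lower envelopes of all dyadic ranges have near-linear total size and can be built by merging.

In type II, $O(1)$ periods of rows and the two artificial rows suffice.

In type I, these envelopes give the minimum over all translates of $v$, and a translate that attains it. If $u$ is known, the tail of its anchor is a shortest path of $G$. So we build a second family of envelopes, with each lift $x$ restricted to the targets where $F[x,v]=d_G(x,v)$. There are $O(K)$ such restrictions in range. The second family gives $E[u,v]$ at known entries, and comparing the two families tells which entries are known. Binary search finds the intervals. ∎

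**Lemma 4.4.** At a point that we need, every ordinary row has integer part at least $d_G(s,v)$. Suppose the shortest path from $s$ to $v$ visits a row. Lift it, and let $u^*$ be its first row. At the corresponding point, $u^*$ is known, has integer part $d_G(s,v)$, and beats all other rows.

*Proof.* If $u$ has an ordinary anchor $x$, its integer part is at least $d_H(s,x)+F[x,v]$. In type II it is even at least $A[s,x]+F[x,v]$. If the anchor is $\pm L$, uncrossing shows that it is at least $d_H(s,v)$.

So equality with $d_G(s,v)$ forces $x=u^*$, by uniqueness of shortest paths. Any $u\ne u^*$ with this anchor pays a positive multiple of $\delta$. The same lower bound holds for all translates of $v$, so $u^*$ is known. ∎

### 4.3 Zones

Let $u$ be active and known at $(s,v)$. Its ray is a shortest path of $H$, and its tail is a shortest path of $G$. Moreover, no arc of a shortest path of $G$ from a row to $v$ cuts off $u$. Indeed, for such an arc starting at $y$, uniqueness gives $d_G(y,v)-\tilde d(y,u)<d_G(u,v)$. By Lemma 4.1, $u$ would then be inactive or unknown.

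Let $x\le y$ be active and known at $p=(s,v)$. Their two rays and the boundary of $\phi$ from $x$ to $y$ form the *ray loop*. Their two tails and the same boundary arc form the *tail loop*. We normalize winding numbers to be zero in $\sigma$. The inside of the ray loop is the *sector*.

The *zone* of $[x,y]$ at $p$ consists of the edges of the four paths, and the edges that have a side point with nonzero winding number in one of the loops.

**Lemma 4.5.**

(a) If $x\le x'\le y'\le y$ are active, the zone of $[x',y']$ is contained in that of $[x,y]$. In particular, the zone contains the ray and tail of every active row in $[x,y]$.

(b) We can test in $\hat O(1)$ time whether the zone contains an edge updated since $\tau_i$.

(c) Suppose a side point of $e$ lies outside the sector and has nonzero winding number in the tail loop. Then the shortest path from some end of $e$ to $v$ stays in the zone and runs into one of the two tails.

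*Proof.* The shortest paths from the rows to $v$ form a tree. Perturb its arcs so that they meet only at their ends. All active rows of $[x,y]$ then lie on the boundary of the region of $H$ that is reachable from $a$ without crossing an arc.

Let $\gamma$ run from $x$ to $y$ just inside this region, along $\phi$ and over the outermost arcs. Together with the two tails, $\gamma$ forms a simple closed curve. Let $\Delta$ be its side that does not contain $\sigma$.

A ray meets an arc in at most one subpath, so the rays to $x$ and $y$ do not enter the pockets below these arcs. The pockets therefore lie in the sector. Outside the sector, the winding number of the tail loop is thus the indicator of $\Delta$, up to one global sign. So we first count the updates on the four paths, then those in the sector, then those in the tail loop. Nothing can cancel, which proves (b).

A shortest path to $v$ that starts in $\Delta$ cannot cross $\gamma$, because it would first meet a row or an arc and then follow the tree. So it stays in $\Delta$ until it joins a tail. This proves (c). It also shows that the region $\Delta$ of a subinterval lies in $\Delta$. The rays from $s$ form a tree, so the sectors are nested too, which proves (a). ∎

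## 5 The Search

A *cell* is an interval $[it^e,(i+1)t^e]$ with $1\le e\le h$, or all of $\mathbb Z$. The cell of a coordinate is the smallest cell with that coordinate in its interior. For a point $q$, let $\rho(q)$ be the product of its two cells.

A *coarser* point is obtained by replacing one or both coordinates by an endpoint of a cell that contains that coordinate in its interior. There are $O(h^2)$ coarser points $q'$, and they satisfy $\rho(q')\supseteq\rho(q)$. Outside the range nothing is known, and the analysis extends $f$ by moving each coordinate to the nearest one in range.

A *node* is a dyadic interval of rows. It is known at $q$ if all its rows are. It is *special* at $q$ if, in addition, none of its rows is known along the whole source cell, or none is known along the whole target cell.

We can compute exact minima for special nodes. A row stops being known inside $O(h)$ cells, so there are $\hat O(K)$ pairs of a node and a coordinate that makes it special. For each pair, (M) says that the right child takes over from the left child at a single value of the other coordinate. We find these values bottom-up by binary search.

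### 5.1 The algorithm

For a node $N=[l,r]$ known at $q$, we keep a *bound* $B(N,q)\le\min_{u\in N}f_u(q)$, initially $-\infty$. Each sequence of versions with the same index also has memories $M_0,\dots,M_h$. The memory $M_i$ keeps the largest bound found for $(N,q)$ during $T_i$.

We may raise $B(N,q)$ to any of the following values.

1. The exact minimum, if $N$ is a single row or is special.
2. The smaller of the bounds of its children.
3. The value $B(N,q')+f_l(q)-f_l(q')$ for a coarser $q'\ge q$ at which $N$ is known. For $q'\le q$, use $r$ in place of $l$.
4. The value $\min\{M_i[N,q],f_l(q),f_r(q)\}$, provided the anchors of $l$ and $r$ are known at $q$ and their zone has no edge updated since $\tau_i$.

Rule 3 is valid by (M). We will use it in this form: if $w\le l$, $q'\ge q$ and $B(N,q')\ge f_w(q')$, then the rule gives $B(N,q)\ge f_w(q)$. The symmetric statement also holds.

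To see that rule 4 is valid, consider an active row of $N$. By Lemma 4.5(a), its path had the same length when the memory was written, so its value is at least $M_i[N,q]$. By (L), the minimum over $N$ is attained at an active row, at $l$, or at $r$.

There are three mutually recursive procedures.

- To *visit* $(N,q)$, probe $(N,q')$ for every coarser $q'$ at which $N$ is known, and then apply the rules.
- A *descent* from $N$ visits $N$. It then repeatedly visits both children and moves to the one with the smaller bound. On reaching a single row, it applies the rules again along its path, bottom-up.
- To *probe* $(N,q)$, repeat the following $R$ times: make a descent from $N$, and then $R$ descents from every node on its path.

Here $R$ is a sufficiently large polylogarithm. The recursion has depth at most $2h$, so a probe takes $\hat O(1)$ time.

The *front* $\Phi(\rho)$ of a rectangle is the set of rows that no single row beats throughout $\rho$. By (M), a row is in the front exactly when it beats all smaller rows at the upper corner and all larger rows at the lower corner. Larger rectangles have larger fronts. A row outside the front is beaten throughout $\rho$ by one of the two front rows adjacent to it.

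At a point $q$, let $N^+$ be the smallest interval containing $N$ whose ends lie in $\Phi(\rho(q))$. It is unbounded on a side that has no such row. Let $\bar N$ be the interval from the first to the last front row inside $N$. Put
$$\Psi(N,q)=\min_{u\in N^+}f_u(q).$$
This minimum is attained at a front row. A probe *succeeds* if it ends with $B(N,q)\ge\Psi(N,q)$. The algorithm never computes fronts and does not know which probes succeed.

**Finding one distance.** Suppose we want $d_G(s,v)$. In type I, if both ends of the cell of $s$ are in range, we first solve these two sources recursively with the same $v$. We keep only the rows between their first rows. This keeps $u^*$, since shortest paths to $v$ do not cross. If an end is out of range, every known node is special.

For each of the $O(1)$ lifts of $v$, keep a pool of probed nodes that partition the remaining known rows. Treat the pools in turn. Take the node with the smallest bound. If it is a single row, record its value. Otherwise replace it by its children and probe them. A pool stops when the integer part of its smallest bound is at least the best recorded length. In type II we start by recording $d_H(s,v)$.

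By Lemma 4.4 the result is $d_G(s,v)$, and the anchor of the recorded row gives the path and its counters.

The $\eta$-coefficient of a finite bound is always a row of its node. So in the pool of $u^*$, a successfully probed node is split only if it contains $u^*$. Once $d_G(s,v)$ is recorded, no successfully probed node is split in any pool. Hence a distance costs $\hat O(1)$ time, plus $\hat O(1)$ for each failed probe.

### 5.2 Why a failed probe makes progress

Fix $q$ and write $\rho=\rho(q)$. Assume for now that all recursive probes at coarser points succeed.

Call a node *$\theta$-easy* if it is a union of polylogarithmically many nodes whose bounds reach $\theta$ as soon as they are visited. Then $R$ descents raise its own bound to $\theta$. Indeed, a descent follows nodes below $\theta$, and it raises the last of them to $\theta$ by rule 2.

Let $\rho_0=\rho$, and obtain $\rho_{i+1}$ from $\rho_i$ by replacing both cells by their parents. A corner $q'$ of $\rho_i$ has $\rho(q')\supseteq\rho_{i+1}$.

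**Lemma 5.1.** Suppose $N$ is known throughout $\rho_i$ and lies strictly between consecutive rows $w<w'$ of $\Phi(\rho_i)$, one of which may be missing. Then $N$ is $\min\{f_w(q),f_{w'}(q)\}$-easy.

*Proof.* Let $q^-$ and $q^+$ be the lower and upper corners of $\rho_i$. Every row between $w$ and $w'$ is beaten by $w$ at $q^+$ or by $w'$ at $q^-$. The difference $f_u(q^+)-f_u(q^-)$ is monotone in $u$. Comparing it with $f_w(q^+)-f_{w'}(q^-)$ splits these rows into a prefix beaten by $w$ and a suffix beaten by $w'$.

Let $x<x'$ be the consecutive rows of $\Phi(\rho_{i+1})$ around the split. Cut $N$ at the split, at $x$ and $x'$, and at the $O(1)$ places where rows stop being known along a side of $\rho_{i+1}$. This gives $O(\log n)$ nodes.

Consider one of them in the prefix. If it is not known throughout $\rho_{i+1}$, it is special at $q^+$. If it lies in $[w,x]$, its probe at $q^+$ reaches the minimum over $[w,x]$. Either way its bound at $q^+$ is at least $f_w(q^+)$, and rule 3 applies. The suffix is symmetric.

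The remaining nodes lie between $x$ and $x'$ and are known throughout $\rho_{i+1}$. Recurse on them, noting that $f_x(q)\ge f_w(q)$ and $f_{x'}(q)\ge f_{w'}(q)$. After $h$ steps nothing is known throughout the rectangle. ∎

Consider the two axis-parallel segments through $q$ that span $\rho$. Split the front rows of $N^+$ into left and right at the middle of $N$. The node $N$ is *critical* if both of the following hold on each segment:

- at the upper end, some front row of the right child beats all the left rows;
- at the lower end, some front row of the left child beats all the right rows.

**Lemma 5.2.** Suppose $N$ is known throughout $\rho$, has children, and is not critical. Then one child is $\Psi(N,q)$-easy.

*Proof.* A child without front rows is easy by Lemma 5.1. Otherwise, by symmetry, some left row $w$ beats all front rows of the right child $N_2$ at the upper end $q'$ of a segment.

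The maximal nodes inside $\bar N_2$ then reach $f_w(q')$ when probed at $q'$. Rule 3 raises them to $f_w(q)\ge\Psi(N,q)$. Lemma 5.1 handles the rest of $N_2$. ∎

**Ranks.** In type I, say that a row $u$ has a *left shortcut* at $s$ if $A[s,x]+d_{\tilde G}(x,u)<A[s,u]$ for some $x<u$. Define right shortcuts symmetrically. By the Monge property, these hold on a prefix and a suffix of the sources.

A row is *steady* on $\rho$ if none of four properties changes within $\rho$: leaning left, leaning right, having a left shortcut, and having a right shortcut. The changes for one row occur in $O(h)$ cells.

An interval with ends in $\Phi(\rho)$ is *inner* if its rows, and the two rows next to it, are known throughout $\rho$. A steady front row of an inner interval has none of the four properties, since otherwise another row would beat it throughout $\rho$. So it is active on all of $\rho$, and in type I its rays are shortest paths of $\tilde G$.

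An inner interval has *rank* $h+1$ if it contains an unsteady row. Otherwise, take the union of its zones over all points of $\rho$. Its rank is the least $i$ such that this union has no edge marked in $T_i$. Marks include future updates, so ranks are used only in the analysis. By Lemma 4.5(a), passing to a subinterval cannot increase the rank.

**Skeletons.** A *skeleton* of $N$ is a subtree rooted at $N$ whose leaves partition $N$. Each leaf is either $\Psi(N,q)$-easy or is designated an *exit*.

Suppose $N^+$ is inner and has rank $i$. Walk down from $N$, always leaving the easy child of Lemma 5.2 as a leaf, chosen by the first condition that fails. Stop at a single row or at a critical node $I$. In the latter case, cut $I$ at its middle and at the ends of $\bar I$. The nodes outside $\bar I$ are easy by Lemma 5.1.

- If $\bar I$ has rank $i$, the $O(\log n)$ nodes inside it are exits. We call $(I,q)$ their *owner*, of rank $i$.
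- If $\bar I$ has smaller rank, continue recursively in each of these nodes.

The skeleton has polylogarithmic size, since there are only $h+2$ ranks.

An arbitrary known node splits into $O(\log n)$ nodes, each of which is special, is a single row, is covered by Lemma 5.1, or has an inner $N^+$. So every known node has a skeleton.

For each exit $N'$ and each node $N''$ in the skeleton of $N'$, the owner has a *task*: achieve $B(N'',q)\ge\Psi(N',q)$. The task is *completed* when this inequality, having been false after a visit to $N''$, becomes true.

**Lemma 5.3.** A failed probe completes a task.

*Proof.* By induction we may assume that all recursive probes succeed. Consider a round that begins with the bound of $N$ below $\theta=\Psi(N,q)$, and follow its first descent through the skeleton.

If the descent reaches an internal node whose children both have bound at least $\theta$, rule 2 raises that node. If it reaches an easy leaf, the $R$ descents from that leaf raise it. If it reaches an exit $N'$, then the bound of $N'$ is below $\Psi(N',q)$, and we continue in the skeleton of $N'$ with this larger threshold.

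So each round either completes a task or raises a new node of the skeleton of $N$ to $\theta$. The latter can happen fewer than $R$ times. ∎

## 6 Counting the Tasks

Every owner has $\hat O(1)$ tasks. Throughout the counting we fix the size of $I$ and the sizes of the two cells, which costs a factor $\hat O(1)$.

**Rank $h+1$.** At a critical node, the minimum over $I$ moves from the left child to the right child along both segments. By (M), once $I$ and one cell are given, there are $\hat O(1)$ choices for $q$. An unsteady row in $I$ leaves $\hat O(K)$ choices for $I$ and one cell. So each version has $\hat O(K)$ tasks of this rank.

**Rank $i\le h$.** Fix a sequence of versions and an epoch $T$ of level $i$. The versions built during $T$ agree on unmarked edges. Let $G_T$ give each edge its largest weight among them. Let $f^T$ and $g^T$ be its functions, with canonical costs in both types.

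An unmarked shortest path of a version is also shortest in $G_T$. Suppose an inner interval has rank at most $i$. Its front rows then satisfy $f_u=g^T_u$ on $\rho$, while $f_x\le g^T_x$ for all rows $x$. Therefore, within this interval:

$$\begin{gathered}u\in\Phi(\rho)\text{ if and only if }g^T_u<g^T_x\\ \text{for all }x<u\text{ at the upper corner, and for all }x>u\text{ at the lower corner.}\end{gathered}\tag{H}$$

In type II, each rectangle contains a queried point, so the right sentinel has its ordinary value at the lower corner.

**Lemma 6.1.** Each task of rank $i$ is completed at most once during $T$.

*Proof.* Let $(I,q)$ be an owner of rank $i$. By (H), the interval $I^+$, its front rows, and their paths are the same in all versions in which it is such an owner. Critical nodes, easy children, zones, ranks and thresholds inside $I$ depend only on these data. So the tasks are the same too.

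A completed task is recorded in $M_i$. In a later version, the anchors of the ends of its node lie in $I^+$. By Lemma 4.5(a), rule 4 applies at the first visit. The values $f_l(q)$ and $f_r(q)$ are at least the threshold, so the inequality is restored. ∎

The following is the main lemma. The zone of an owner is the union of the zones of $\bar I$ over $\rho(q)$.

**Lemma 6.2.** For every edge $e$, only $\hat O(K+m)$ owners of rank $i$ complete a task during $T$ and have $e$ in their zone.

*Proof.* **Step 1: the owners lie within $O(1)$ periods.** Their rays are shortest paths of $H$ under the weights of $G_T$. So their rows lie within $O(1)$ periods. In type I we must also bound their targets, which may wind very differently in different versions.

Take two owners, and suppose the targets of the first lie $c$ periods to the right of those of the second. Each completed its task while finding some distance. The corresponding point and its source cell lie in the owner's rectangle.

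Let $\pi_1$ be the ray and tail of a front row $u$ of the first owner, from the upper end $s$ of that source cell to the queried target. Define $\pi_2$ likewise for the second owner, from the lower end. By Section 4.3, neither path crosses its own translates. So $\pi_1$ meets $c-O(1)$ translates of $\pi_2$, and reaches them in order from left to right.

The two rays meet in at most one translate, and so do the two tails. Suppose the ray of $\pi_1$ meets the tails of two translates, first at $y$ and then at $y'$, the second translate being $j>0$ periods further right. Start from the translate of $s$ by $j$ periods. Follow the translated ray to the translate of $y$, then the tail to $y'$, then the ray to $u$. The middle part is a shortest path of $G_T$. So this walk is strictly shorter than the ray, and it is unmarked.

The search kept only rows up to the first row of the true shortest path from $s$, and no arc of that path cuts off $u$. Hence our walk meets that path. Replace the beginning of the walk by the beginning of that path. We obtain a walk in $\tilde G$ from $s$ to $u$ that is shorter than the ray. This contradicts steadiness.

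So the ray of $\pi_1$ meets only $O(1)$ of the translates. The mirror argument applies to the ray of $\pi_2$. Hence $c=O(1)$.

**Step 2: a node and one cell leave $\hat O(1)$ owners.** Suppose two owners share $I$ and the target $v$, but have different source cells. At the upper end of the earlier cell, a row of the right child has smaller $g^T$ than every row of the left child. At the lower end of the later cell the reverse holds. This contradicts the Monge property of $A$. So $I$ and the target cell leave $\hat O(1)$ owners.

We may therefore discard the $\hat O(K)$ owners for which some row of $I$ starts or stops leaning, in $G_T$, within the target cell. By (H) and (L), a front row of $I^+$ does not lean left in $G_T$ at the last target of the cell, nor right at the first. So the front rows of $I$ are now active in $G_T$ throughout $\rho$. By (H) again, they belong to the front of $f^T$.

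Let $y$ be the best front row of the right child at the upper end of the segment on which the target varies. In $G_T$, the anchor of any row of the left child then lies between the left end of $I^+$ and $y$. In the owner's version, $y$ beats all other rows in this range. So $y$ beats the whole left child in $f^T$. The symmetric statement holds at the lower end. By (M) for $f^T$, the node $I$ and the source cell leave $\hat O(1)$ owners.

**Step 3: the three ways for $e$ to lie in a zone.**

*Case 1: a side point $\xi$ of $e$ lies in a sector.* Only $O(1)$ lifts of $\xi$ can do so; fix one. Choose leftmost shortest paths between all sources and rows in the strip. The pairs whose path has $\xi$ on its left are bounded by a decreasing staircase. This staircase passes through the product of the owner's source cell and $I$.

For each $I$, discard the first two and last two cells that the staircase meets. By Step 2, this discards $\hat O(K)$ owners. Among the rest, if $I<I'$, then the source cell of $I'$ precedes that of $I$.

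The target cell of $I'$ cannot also precede that of $I$. Otherwise, take front rows $u\in I$ and $u'\in I'$. In $f^T$, the row $u'$ would beat $u$ at one point and lose to it at a larger point, contrary to (M). So the pairs of a node and a target cell form a monotone chain, of size $O(K+m)$. Step 2 finishes this case.

*Case 2: a side point $\xi$ lies in no sector, but has nonzero winding number in the tail loop for some target $v$.* Fix $v$. In type I, Lemma 4.5(c) shows that the enclosed lift of $e$ has an end whose shortest path in $G_T$ ends at this lift of $v$. At most two lifts of $e$ qualify; fix one.

Take two such owners whose nodes are disjoint modulo the period. Their four end rows are active in $G_T$. By Lemma 4.1 and uniqueness, none of them is cut off by an arc of the four tails. Draw the two curves $\gamma$ of Lemma 4.5 with respect to these four tails. The two closed curves do not cross, and each $\gamma$ can be reached from $\sigma$ without crossing either. So the two regions $\Delta$ are disjoint, and cannot both contain $\xi$.

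Each target thus has $O(1)$ nodes. Step 2 gives $\hat O(m)$ owners.

*Case 3: neither of the above.* Let $\bar I=[x,y]$. Whenever $e$ lies on one of their rays, it lies on both, and the same holds for their tails.

Suppose $e$ lies on both rays for all sources of the cell. Then $A[s,x]-A[s,y]$ is constant on the cell. By the Monge property, so is the difference of any two rows in between, and $I$ is not critical. The same argument applies to tails; there, equal integer parts are always resolved in favor of the larger row.

So the ray or the tail of $x$ starts or stops using $e$ within a cell. The sources, or targets, whose shortest path to $x$ uses $e$ form a cyclic interval. Each row therefore has $O(1)$ such cells, and Step 2 gives $\hat O(K)$ owners. ∎

The zone of an owner of rank $i$ contains an edge of $P$ that is marked in $T_{i-1}$. Each epoch has $t$ children. By Lemmas 6.1 and 6.2, a phase completes
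$$\hat O\big((K+m)(|P|+N_P)\big)$$
tasks in total. By Lemma 5.3, finding a distance costs $\hat O(1)$ time apart from this total.

## 7 Storing the Output

It remains to build the output table from few distances. Arrange the targets in a balanced search tree and process them top-down. The *neighbors* of $v$ are its nearest ancestors on the left and on the right.

For a target $v$, we bisect the sources recursively. For an interval $[s_1,s_2]$, find the shortest paths from both ends to $v$. They are *aligned* if they end at the same lift of $v$ in type I, or if $v\notin[s_1,s_2]$ in type II. The paths from all sources of the interval then lie in the closed *lens* between these two.

We stop at a single source, or at an aligned interval to which one of the following rules applies.

1. The two paths have the same lifted first row, or they both avoid the rows and are homotopic in $H$. Then so do the paths between them. Refer to a table for $d_H$.
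2. Both lengths equal those in version $(j,l-1)$, and the lens contains no side point of an update in $(\tau_{l-1},\tau_l]$. Refer to that version.
3. The same holds for version $(j-1,l)$ and the updates in $(\tau_{j-1},\tau_j]$. Refer to that version.
4. For a neighbor $v'$, the interval is also aligned, and $d_G(s,v)-d_G(s,v')$ is the same at both ends. Refer to $v'$.

In rules 2 and 3, the weights of the two versions are comparable edge by edge, so equal lengths imply equal paths. The weights inside the lens agree, so all the paths agree. In rule 2 the counters differ by a constant and a tabulated boundary term.

In rule 4, two of the four paths must cross. Equality and uniqueness put their common vertex on all four, and hence on every path in between. The reference chains have length $O(\log n)$.

**Analysis.** Call an interval that is split a *failure*. Each target has $O(\log n)$ failures per version that are not aligned. We count the aligned ones, for a fixed index $(j,l)$ and a fixed interval size.

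First consider failures whose two lengths equal those in version $(j,l-1)$. Their lens contains a side point of an update in $T_{l-1}$. The lenses of one target have disjoint interiors. So each update accounts for $O(m)$ of these failures in each of at most $t$ versions.

Identify each remaining failure with its target, interval and two lengths. Within $T_j$, the weights of this sequence of versions only increase. A failure is *alive* from its first appearance until one of its lengths changes. Its lengths differ from those at time $\tau_{l-1}$, so it appears in at most $t$ versions. If $l=j$, there is only one version.

We claim that, at any time, an edge $e$ lies in the closed lenses of $\hat O(K+m)$ alive failures.

For $O(m)$ of them, a side point of $e$ is inside the lens. In the others, $e$ is on both paths. Fix the direction in which it is traversed. Whether rule 1 fails then depends only on the two paths up to $e$. The shortest paths from the sources to a fixed vertex do not cross, so their lifted first row changes $O(K)$ times. Hence only $O(K)$ intervals occur.

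Fix one such interval. Group its targets by their winding number in type I, or by their side of the interval in type II. There are $O(1)$ groups. Suppose two targets in one group have the same depth in the search tree. When the later failure first appeared, its target had a neighbor between the two. The paths to that neighbor were trapped between paths through $e$, so rule 4 applied. This is a contradiction. Each interval therefore has $O(\log n)$ targets, and the claim follows.

Since rule 3 does not apply, the closed lens of each failure contains an edge marked in $T_{j-1}$. The claim bounds the failures alive at the end of $T_j$ by $\hat O(K+m)$ per such edge. It also bounds the failures that die by $\hat O(K+m)$ per update in $T_j$.

Summing over the epochs gives $\hat O\big((K+m)(|P|+N_P)\big)$ failures. Each needs $O(1)$ distances. Together with Section 6, and the $\hat O(K+m)$ preprocessing per version, this proves Theorem 3.2. ∎

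## References

[ACG12] I. Abraham, S. Chechik, C. Gavoille. Fully dynamic approximate distance oracles for planar graphs via forbidden-set distance labels. STOC 2012.

[AD16] A. Abboud, S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. FOCS 2016. arXiv:1605.03797.

[AGMW18] A. Abboud, P. Gawrychowski, S. Mozes, O. Weimann. Near-optimal compression for the planar graph metric. SODA 2018. arXiv:1703.04814.

[AV26] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.

[DI04] C. Demetrescu, G. F. Italiano. A new approach to dynamic all pairs shortest paths. J. ACM, 2004.

[DPW22] D. Das, M. Probst Gutenberg, C. Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. SODA 2022. arXiv:2606.01809.

[Eri10] J. Erickson. Maximum flows and parametric shortest paths in planar graphs. SODA 2010.

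[FR06] J. Fakcharoenphol, S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. JCSS, 2006.

[GGK25] P. Gawrychowski, E. Gorbachev, T. Kociumaka. Core-sparse Monge matrix multiplication: improved algorithm and applications. arXiv:2408.04613.

[GK18] P. Gawrychowski, A. Karczmarz. Improved bounds for shortest paths in dense distance graphs. ICALP 2018.

[GPPR04] C. Gavoille, D. Peleg, S. Pérennes, R. Raz. Distance labeling in graphs. J. Algorithms, 2004.

[HKNS15] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.

[INSW11] G. F. Italiano, Y. Nussbaum, P. Sankowski, C. Wulff-Nilsen. Improved algorithms for min cut and max flow in undirected planar graphs. STOC 2011.

[Kle05] P. N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.

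[KMNS12] H. Kaplan, S. Mozes, Y. Nussbaum, M. Sharir. Submatrix maximum queries in Monge matrices and Monge partial matrices, and their applications. SODA 2012.

[KMS13] P. N. Klein, S. Mozes, C. Sommer. Structured recursive separator decompositions for planar graphs in linear time. STOC 2013.

[KW26] A. Karczmarz, M. Włodarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473.

[Lab26a] Near-optimal distance labeling for unweighted planar graphs. arXiv:2612.41099.

[Lab26b] Planar distance and routing labels with $\tilde O(n^{1/3})$ bits. arXiv:2612.42316.

[LP19] J. Li, M. Parter. Planar diameter via metric compression. STOC 2019.

[MVV87] K. Mulmuley, U. V. Vazirani, V. V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.

[OvL81] M. H. Overmars, J. van Leeuwen. Maintenance of configurations in the plane. JCSS, 1981.

[Shu72] B. O. Shubert. A sequential method seeking the global maximum of a function. SIAM J. Numer. Anal., 1972.

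[Tho04] M. Thorup. Fully-dynamic all-pairs shortest paths: faster and allowing negative cycles. SWAT 2004.

[Tis15] A. Tiskin. Fast distance multiplication of unit-Monge matrices. Algorithmica, 2015.

[ZP26] D. W. Zheng, D. Prigan. Faster planar diameter using pseudoline envelopes. arXiv:2611.05019.
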